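# Principally polarized Lagrangian fibrations come from K3 surfaces or cubic fourfolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\to\mathbb P^n$ be a Lagrangian fibration of a compact hyperkähler manifold. Suppose that an integral class on $X$ restricts to a principal polarization on the smooth fibres. We prove that $X$ is of $\mathrm{K3}^{[n]}$ or OG10 deformation type. We assume nothing about the singular fibres, and we do not assume that the smooth fibres are Jacobians. We also prove Sawon's conjecture on Lagrangian fibrations by compactified Jacobians in every genus.

## 1. Introduction

Throughout, $X$ is a compact irreducible hyperkähler manifold of dimension $2n\ge4$, with symplectic form $\sigma$ and Beauville–Bogomolov form $q$.

### Previous results

Sawon conjectured that if the compactified Jacobian of a family of integral Gorenstein curves over $\mathbb P^n$ is a Lagrangian fibration, then the family is a complete linear system on a K3 surface. This was proved:

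- for $n=2$, by Markushevich [Mk];
- when the discriminant has degree greater than $4n+20$, by Sawon [S1];
- for non-hyperelliptic curves of genus $3$, $4$, $5$, with a variant for hyperelliptic curves of genus $3$, by Sawon [S2].

Debarre, Huybrechts, Macrì and Voisin [DHMV] studied the more general situation in which a class on $X$ induces a principal polarization on the fibres. They computed the Riemann–Roch polynomial for every $n$. They determined the deformation type for $n=2$, and proved O'Grady's conjecture that a numerical $\mathrm{K3}^{[2]}$ is of $\mathrm{K3}^{[2]}$ type. The recent classification result [FWZ] also concerns fourfolds. To my knowledge, the deformation type was not known for any $n\ge3$.

### New results

**Theorem A.** *Let $f:X\to\mathbb P^n$ be a Lagrangian fibration and $L=f^*\mathcal O(1)$. Suppose that $\theta\in H^2(X,\mathbb Z)$ satisfies $\int L^n\theta^n=n!$. Then $X$ is of $\mathrm{K3}^{[n]}$ type, or $n=5$ and $X$ is of OG10 type.*

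*If moreover $\operatorname{Pic}X=\mathbb ZL\oplus\mathbb Z\theta$, then $X$ is birational over $\mathbb P^n$ to one of the following:*

1. *the relative $\operatorname{Pic}^{n-1}$ of a complete linear system of genus $n$ curves on a K3 surface;*
2. *the intermediate Jacobian fibration of a smooth cubic fourfold.*

**Corollary B.** *Suppose that $l,m\in H^2(X,\mathbb Z)$ satisfy $\int l^{2n}=0$ and $\int l^nm^n=n!$. Then $X$ is of $\mathrm{K3}^{[n]}$ or OG10 type. In particular, each of these deformation types is characterized by its lattice and Fujiki constant. Thus O'Grady's conjecture holds in every dimension.*

**Theorem C (Sawon's conjecture).** *Let $Y\to\mathbb P^n$ be a flat family of integral Gorenstein curves such that $\overline J{}^d(Y/\mathbb P^n)$ is a Lagrangian fibration. Then $Y$ is the universal curve of a complete linear system on a K3 surface.*

Corollary B uses the 2026 preprints on the SYZ conjecture, the base and multiple fibres [EM, OAI, KOS, KV]. Theorems A and C do not use them.

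### Method

The sections of the fibration over a general line form a lattice, which is rationally spanned by a root system. The relative theta divisor determines a weight of norm $(n-1)/2$. An inequality (Proposition 5.3) bounds the dimension of the subvariety of a fibre swept out by any weight. For $n\ge4$ it leaves only type $A$, which gives Jacobians, and $E_6$, which gives cubic threefolds.

The ruling of the theta divisor is taken from [DHMV]. The lattices are analogues of Shioda's Mordell–Weil lattices, and sections over lines are also studied in [KS]. The use of Weyl groups and polar classes of Gauss maps is inspired by Krämer [Kr].

Write $B=\mathbb P^n$, and let $I=\mathbb P(\Omega_B)\subset B\times B^\vee$ be the incidence variety.

## 2. Proof of Theorem C

Let $\pi:Y\to B$ be the projection. By [S1, §§2.2, 4.2], $Y$ is smooth, the curves have genus $n$, and $R^1\pi_*\mathcal O_Y\cong\Omega_B$. As in [S2, §2], the relative canonical map is a finite morphism $\varphi:Y\to I$ with $\omega_{Y/B}=\varphi^*\mathcal O(1,1)$. Hence
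$$\omega_Y=\varphi^*\mathcal O(-n,1).$$

Let $Y\to S\to B^\vee$ be the Stein factorization, and let $F$ be a general fibre of $Y\to S$. Since $\dim Y=n+1$, we have $\dim F\ge1$. Moreover $F$ is smooth, it is finite over a hyperplane of $B$, and $\omega_F=\pi^*\mathcal O(-n)|_F$.

The Kobayashi–Ochiai theorem says that a Fano manifold of dimension $d$ has index at most $d+1$, with equality only for $\mathbb P^d$. So $F\cong\mathbb P^{n-1}$, and $F$ maps isomorphically onto its hyperplane.

The map $Y\to S\times_{B^\vee}I$ is therefore finite and birational onto a normal variety, so it is an isomorphism. Thus $S$ is a smooth surface, and $Y\subset B\times S$ is a divisor of class $\mathcal O(1)\boxtimes H$, where $H$ is the pull-back of $\mathcal O_{B^\vee}(1)$.

Comparing adjunction with the formula for $\omega_Y$ gives $\omega_S\cong\mathcal O_S$. Also $H^1(\mathcal O_S)=H^1(\mathcal O_Y)=H^0(\Omega_B)=0$, so $S$ is a K3 surface. The curves $Y_b$ form an $n$-dimensional linear subsystem of $|H|$. They have genus $n$, so $\dim|H|=n$. ∎

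## 3. The theta divisor and the singular fibres

We turn to Theorem A. The following facts are in [DHMV, Theorem 3.1, its proof, and §3.2]. The last one rests on [Dr] and [Mar, §3].

- After changing the sign of $\theta$ if necessary, $q(L,\theta)=1$. For every line bundle $x$,
$$\chi(X,x)=\binom{q(x)/2+n+1}{n}.\tag{1}$$
- We may deform $X$, keeping the fibration, so that $\operatorname{Pic}X=\mathbb ZL\oplus\mathbb Z\theta$. **We assume this from now on.** Then $X$ is projective and $\theta$ is $f$-ample.
- After adding a multiple of $L$ to $\theta$, we have $Rf_*\theta=\mathcal O_B$. The unique divisor $\Theta\in|\theta|$ is prime, and $q(\Theta)=-2$.
- A dense open subset of $\Theta$ is a $\mathbb P^1$-bundle over a smooth variety. Its fibres, which we call *rulings*, have $\Theta$-degree $-2$ and $L$-degree $1$.

By base change, $\Theta$ contains no whole fibre. Every vertical divisor has class a multiple of $L$, so it is a pull-back from $B$. Hence $f^*D$ is prime for every prime divisor $D\subset B$.

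A holomorphic 2-form on a $\mathbb P^1$-bundle is pulled back from the base. Thus every covering family of rational curves on $\Theta$ is tangent to the characteristic foliation $\ker\sigma|_\Theta$, and its general member is a ruling.

The form $\sigma$ identifies the tangent spaces of $X_b$ at smooth points of $f$ with $T_b^*B$. At such a point, if $\Theta_b$ is smooth, $df$ sends the characteristic direction to the conormal direction of $\Theta_b$. This is the value of the Gauss map $\Theta_b\dashrightarrow\mathbb P(T_bB)$.

Let $\Delta\subset B$ be the discriminant and $\mathbb G$ the Grassmannian of lines in $B$. Let $A\to B\setminus\Delta$ be the abelian scheme acting on $X$. Let $V$ be the local system $H_1(A_b,\mathbb Z)$, identified with its dual by $\theta$.

**Proposition 3.1.**

*(a) A general line is the image of a ruling, and the general $(A_b,\theta)$ is indecomposable.*

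*(b) For $b$ general in a component of $\Delta$, the fibre $X_b$ is irreducible. It has normal crossings along an abelian $(n-1)$-fold $Z_b$, on which $\theta$ is principal. The local monodromy is the transvection in a primitive vector.*

*(c) No component of $\Delta$ is a hyperplane.*

*(d) $\deg\Delta=6n+18$.*

*(e) $A$ has no nonzero rational section, and $V_{\mathbb C}$ is irreducible.*

*Proof.* Let $b$ be general in a component of $\Delta$, so that $X_b$ is reduced. We use the following description of such fibres [HO, Theorems 1.3, 1.4 and Proposition 2.2], [Ki].

The singular locus $Z_b$ is a disjoint union of abelian $(n-1)$-folds. The transversal singularities are those of a reduced Kodaira fibre. The Hamiltonian vector fields generate an algebraic group $G$, which is an extension of an abelian variety $A'$ by $G_0=\mathbb G_m$ or $\mathbb G_a$. Each component of $X_b\setminus Z_b$ is a $G$-torsor, and the normalization of its closure is the $\mathbb P^1$-bundle
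$$P=G\times^{G_0}\mathbb P^1\to A'.$$
The closures of the one-dimensional $G_0$-orbits are the *characteristic curves*. If $G_0=\mathbb G_m$, the transversal singularities are nodes. If $G_0=\mathbb G_a$, the characteristic curves form Kodaira fibres of type II, III or IV.

*Step 1: degrees.* Let $\zeta$ be a boundary section of $P$, so that $\zeta^2\equiv0$. Write $\theta|_P\equiv e\zeta+\theta'$, with $e\ge1$ and $\theta'$ ample on $A'$. Then $\theta^n\cdot P=n!\,e\,\chi(\theta')$. Since $\theta^n\cdot X_b=n!$, the fibre is irreducible, $e=1$, and $\theta'$ is principal.

Each boundary section maps to a component of $Z_b$ by an isogeny along which $\theta'$ descends. This isogeny is therefore an isomorphism. So in the additive case $X_b$ is unibranch, hence cuspidal. In the multiplicative case the two boundary sections are glued by a translation $a\in A'$. In both cases $e=1$ implies $Z_b\not\subset\Theta$.

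*Step 2: the split cases.* We claim that $G\cong G_0\times A'$ in the additive case, and also in the multiplicative case if $a=0$.

In the additive case, let $C$ be a cuspidal characteristic curve. The map
$$G\to\operatorname{Pic}^1(C),\qquad g\mapsto (g^*\theta)|_C,$$
is $G_0$-equivariant, and $\operatorname{Pic}^1(C)\cong C^{\rm sm}$ is a $G_0$-torsor. A fibre of this map splits $G\to A'$.

In the multiplicative case, the restrictions of $\theta$ to the two boundary sections differ by the extension class of $G$, because $e=1$. If $a=0$, these restrictions are isomorphic, so the class is trivial.

When $G$ splits, $\Theta|_P=\{\mathrm{pt}\}\times A'+\mathbb P^1\times\Theta'$. The Gauss map of $\Theta_b$ is then not dominant.

*Step 3: proof of (a) and (b).* We first show that a general ruling avoids the critical locus of $f$. By Step 1, a divisor of $\Theta$ contained in that locus lies over a subset of codimension two in $B$. It is then a union of components of fibres, and these are Lagrangian. So it is coisotropic, hence tangent to the characteristic foliation, and it misses the general ruling.

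Let $\ell$ be the image of a general ruling. The ruling has normal bundle $\Omega_B|_\ell$ in $X_\ell=f^{-1}(\ell)$, and this bundle has no sections. The $(2n-2)$-dimensional family of rulings is therefore generically finite over $\mathbb G$, and so dominates it.

Consequently the Gauss map of $\Theta_b$ is dominant, both for general $b\in B$ and for general $b$ in each component of $\Delta$. This excludes decomposable general fibres, and it excludes the cases in Step 2. Along a transversal curve, the Néron model thus has connected special fibre of toric rank one. Since the polarization is principal, the monodromy is a primitive transvection.

*Step 4: proof of (c).* Since $a\ne0$, we can choose a smooth point $x$ of the theta divisor $\Theta\cap Z_b$ with $x\pm a\notin\Theta$. The two characteristic curves through $x$ have degree one and are not contained in $\Theta$. So $\Theta$ is smooth at $x$ and transverse to both of them.

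Let $\eta$ be the Hamiltonian field of a local equation of $\Theta$, and let $y=(y_1,\dots,y_n)$ be affine coordinates on $B$. Rulings map to lines, so $\eta(y)\wedge\eta^2(y)=0$ on $\Theta$. Since $\Theta$ is transverse to the $G$-orbit $Z_b$, we have $\eta(y)\ne0$ at $x$.

Suppose that the component of $\Delta$ has an affine linear equation $h$. Near $x$, write $f^*h=uv$. Then $\eta(h)(x)=0$, and the preceding paragraph gives $\eta^2(h)(x)=0$.

On the other hand, the Hamiltonian fields of $u$ and $v$ are tangent at $x$ to the two characteristic curves. By transversality,
$$\eta^2(h)(x)=2\,\eta(u)(x)\,\eta(v)(x)\ne0,$$
a contradiction.

*Step 5: proof of (d)* (compare [S3]). For a general line $\ell$, the natural map $\Omega_{X_\ell/\ell}\to f^*T_B$ is injective, with cokernel of length one along each $Z_b$. Hence $c_2(X)|_{X_\ell}=\sum_{b\in\ell\cap\Delta}[Z_b]$, and
$$\int c_2(X)\,\theta^{n-1}L^{n-1}=(n-1)!\,\deg\Delta.$$
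The terms of degree $2n-2$ in (1) give
$$\frac{1}{12\,(2n-2)!}\int c_2(X)\,x^{2n-2}=\frac{n+3}{2\,(n-1)!}\Big(\frac{q(x)}2\Big)^{n-1}.$$
Put $x=\theta+kL$ and compare the coefficients of $k^{n-1}$.

*Step 6: proof of (e).* Translation by a rational section is a birational automorphism of $X$. It sends $\theta$ to a class $\theta+kL$ of square $-2$, so $k=0$. It therefore preserves $\Theta$, and the section is zero because $\theta$ is principal.

By [SY] and Deligne's invariant cycle theorem,
$$\text{the monodromy invariants in }H^{2j}(A_b,\mathbb Q)\text{ are the multiples of }\theta^j.\tag{2}$$
The representation $V_{\mathbb C}$ is semisimple, and its monodromy group is generated by transvections. So it is an orthogonal sum of a trivial representation and irreducible symplectic ones. By (2) with $j=1$, and by (d), it is irreducible. ∎

## 4. Sections over lines

### The lattice

For a general line $\ell$, put $\mathcal H=H^1(\ell,j_*V)$, where $j:\ell\setminus\Delta\to\ell$ is the inclusion. By Proposition 3.1 and an Euler characteristic count, its rank is $\deg\Delta-4n=2n+18$. It carries a polarized Hodge structure of weight two [Z], whose $(0,2)$-part is $H^1(\ell,\Omega_B|_\ell)\cong\mathbb C$.

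The exponential sequence of the Néron model is
$$0\to j_*V\to\Omega_B|_\ell\to A_\ell\to0.$$
It identifies the group $\Lambda$ of sections of $A$ over $\ell$ with the integral $(1,1)$-classes in $\mathcal H$. This group is torsion-free, by Proposition 3.1(e) and Zariski's theorem on fundamental groups. We give it the positive definite form equal to minus the cup product. By [Z],
$$|\mu|^2=2\int_\ell\mu^*\beta,$$
where $\beta$ is the Betti form, that is, the form representing $\theta$ which is constant in flat real coordinates.

The rational transcendental Hodge structure $T$ of $X$ is irreducible of rank $b_2(X)-2$. It restricts to zero on the smooth fibres, and $\sigma|_{X_\ell}\neq0$. So $T$ embeds in $\mathcal H_{\mathbb Q}$, and $\mathcal H_{\mathbb Q}=T\oplus\Lambda_{\mathbb Q}$.

Beckmann and Song [BS, Theorem 1.1] prove a bound which, for the polynomial (1), reads $b_2(X)\le n+17+12/(n+1)$. Therefore
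$$r:=\operatorname{rk}\Lambda=2n+20-b_2(X)\ \ge\ n+3-\frac{12}{n+1}.\tag{3}$$

Let $\iota$ be the involution of the smooth fibres which preserves $\Theta$ and induces $-1$ on $A$. For a section $s$ of $X_\ell\to\ell$, put $\lambda_s=\frac12(s-\iota s)\in\frac12\Lambda$. Then $\lambda_{s+\mu}=\lambda_s+\mu$ for $\mu\in\Lambda$.

**Lemma 4.1.** $\ \Theta\cdot s=\frac12|\lambda_s|^2-\frac{n+7}4.$

*Proof.* Over $\ell\setminus\Delta$, give $\mathcal O(\Theta)$ the standard metric
$$\|\vartheta\|=(\det Y)^{1/4}\exp(-\pi\,y^{t}Y^{-1}y)\,|\vartheta(z,\tau)|,\qquad Y=\operatorname{Im}\tau,\quad y=\operatorname{Im}z.$$
Its curvature is $\beta$ plus half the curvature of the Hodge line bundle $\det T_B$. The integral of the curvature over $s$ is $\frac12|\lambda_s|^2+\frac{n+1}2$.

Let $t$ be a coordinate at a point of $\ell\cap\Delta$. In a suitable basis, $\tau_{11}-\frac{\log t}{2\pi i}$ and all other entries of $\tau$ are holomorphic. The substitution $\tau_{11}\mapsto\tau_{11}+1$ shifts the first argument of $\vartheta$ by $\frac12$. Hence local sections of $X_\ell$ have the form $z=(\tau_{11}/2,0,\dots,0)+w(t)$, with $w$ holomorphic.

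In the coordinates $(w,t)$, the theta series is holomorphic and not identically zero at $t=0$. So it is a local equation of $\Theta$. The factor in front of it has size $|t|^{1/8}\big|\log|t|\big|^{1/4}$. By Poincaré–Lelong,
$$\Theta\cdot s=\tfrac12|\lambda_s|^2+\tfrac{n+1}2-\tfrac{6n+18}8.\qquad∎$$

Fix a ruling $s$ over $\ell$ and write $\lambda=\lambda_s$. Then
$$|\lambda|^2=\frac{n-1}2,\qquad \Theta\cdot(s+\mu)=-2+\lambda\cdot\mu+\tfrac12|\mu|^2.\tag{4}$$
Taking second differences in $\mu$ shows that $\Lambda$ is an integral lattice.

### Monodromy

The lattices $\Lambda=T^\perp\cap\mathcal H$ form a local system on the set of lines transverse to $\Delta$. Its monodromy group $\Gamma$ is finite. Let $\widetilde{\mathbb G}\to\mathbb G$ be the associated Galois cover, over which the elements of $\Lambda$ are algebraic families of sections.

Let $\mathbb G_b\cong\mathbb P^{n-1}$ be the set of lines through $b$. Evaluation at a general point $b$ gives maps
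$$\operatorname{ev}_b(\mu):\widetilde{\mathbb G}_b\dashrightarrow A_b\qquad(\mu\in\Lambda).$$

**Lemma 4.2.** *The monodromy group of $\Lambda$ on a general $\mathbb G_b$, and on a general pencil in $\mathbb G_b$, is $\Gamma$. The representation $\Lambda_{\mathbb C}$ is irreducible.*

*Proof.* Let $B'\to B$ be the finite part of the Stein factorization of $\{(b,\tilde\ell):b\in\ell\}\to B$. A general line lifts to $B'$, and its preimage in $B'$ is irreducible by Bertini's theorem. So $B'=B$, and $\widetilde{\mathbb G}_b$ is irreducible. Bertini's theorem then gives the statement about pencils.

If $\mu$ is $\Gamma$-invariant, then $\operatorname{ev}_b(\mu)$ is defined on $\mathbb P^{n-1}$, hence constant. It defines a rational section of $A$, so $\mu=0$.

Now let $\Pi\subset B$ be a general plane. Brylinski's theorem says that the Radon transform is an equivalence between perverse sheaves on $\Pi$ and on $\Pi^\vee$, modulo constant sheaves [Br], [KW, Ch. IV]. Apply it to the simple perverse sheaf $\mathrm{IC}(V_{\mathbb C}|_\Pi)$. It shows that $\mathcal H_{\mathbb C}$, as a local system on an open subset of $\Pi^\vee$, has at most one nonconstant irreducible factor. The summand $\Lambda_{\mathbb C}$ has no constant factor, and it is nonzero by (4). So it is irreducible. ∎

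By Proposition 3.1(c), there are lines $\ell_0$ simply tangent to $\Delta$ at one general point and transverse elsewhere. As $\ell\to\ell_0$, two points of $\ell\cap\Delta$ with the same primitive vanishing cycle collide. Up to a constant summand of $V$, this is the collision of two $I_1$ fibres of an elliptic surface into an $I_2$ fibre.

The monodromy around this divisor of $\mathbb G$ is therefore the Picard–Lefschetz reflection $s_\alpha$ in a class $\alpha\in\mathcal H$ of self-intersection $-2$, supported near the collision. Since $T$ is constant, $\alpha\in\Lambda$ and $|\alpha|^2=2$.

Let $R$ be the set of all parallel transports of these classes $\pm\alpha$. It is a root system whose Weyl group lies in $\Gamma$. By Lemma 4.2, it spans $\Lambda_{\mathbb Q}$, and
$$R=R_0^{\oplus k}\quad\text{with $R_0$ irreducible of type $A$, $D$ or $E$.}$$
Let $\Lambda^w$ be the weight lattice of $R$. By (4), it contains both $\Lambda$ and $\lambda$.

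**Lemma 4.3.** *As $\ell\to\ell_0$, the section $\alpha$ tends to zero away from $\Delta$.*

*Proof.* Pass to the local double cover branched along the tangent lines. A rational section of an abelian scheme over a smooth base extends. So $\alpha$ has a limit $\alpha_0$ on $U$, the complement in $\ell_0$ of small discs around $\ell_0\cap\Delta$.

The covering involution sends $\alpha$ to $-\alpha$, so $2\alpha_0=0$. The class of $\alpha_0$ in $H^1(U,V)$ is zero, because $\alpha$ is supported in one of the discs. A transvection and its square have the same invariants, so $H^0(U,V)=0$. Hence $H^0(U,V/2V)\to H^1(U,V)$ is injective, and $\alpha_0=0$. ∎

### The rank function

For $\mu\in\Lambda$ and very general $b$, let $\rho(\mu)$ be the dimension of the image of $\operatorname{ev}_b(\mu)$. Extend $\rho$ to $\Lambda_{\mathbb Q}$ by making it invariant under nonzero scalars. It is $\Gamma$-invariant and subadditive. Since the rulings cover $\Theta$,
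$$\rho(\lambda)=n-1=2|\lambda|^2.\tag{5}$$

**Lemma 4.4.**

*(a) There is a linear map $\nu\mapsto Q_\nu$ from $\Lambda_{\mathbb Q}$ to complex symmetric matrices of size $n-1$, with $\operatorname{rk}Q_\nu=\rho(\nu)$.*

*(b) If $x\in\Lambda$ and $|\lambda+x|^2=|\lambda|^2+2$, then $\det Q_{\lambda+x}=0$.*

*Proof.* (a) Pull $\sigma$ back to the families of rational curves $s$ and $s+\mu$. Both pull-backs vanish on the directions of the curves. Hence the derivative of $\operatorname{ev}_b(\mu)$ at $\ell$, which takes values in $T_b^*B$, annihilates $T_b\ell$.

Locally, lift $\operatorname{ev}_b(\mu)$ to a function $z(v)\in T_b^*B$, homogeneous of degree zero in $v\in T_bB$. We have shown that $\langle v,dz\rangle=0$, so $z=d\langle v,z\rangle$. Thus $dz$ is a Hessian, and it defines a symmetric form on $T_bB/\mathbb Cv$. Take $Q_\mu$ to be this form at a very general point.

(b) By (4), the sections $s+x$ have $\Theta$-degree $-1$. So they lie in $\Theta$ and are not rulings. They cannot cover $\Theta$, and therefore $\rho(\lambda+x)<n-1$. ∎

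## 5. The main inequality

Let $b$ be general. Let $\mathcal P\subset\mathbb G_b$ be the pencil of lines through $b$ in a general plane $\Pi$, and let $C\to\mathcal P$ be the smooth $\Gamma$-cover. The function
$$d(\mu)=\frac1{|\Gamma|}\deg_C\operatorname{ev}_b(\mu)^*\theta$$
is a $\Gamma$-invariant quadratic form on $\Lambda$. We extend it to $\Lambda_{\mathbb R}$.

**Lemma 5.1.** $\ d(\mu)\le n|\mu|^2/r$.

*Proof.* By Lemma 4.2, $d$ is a multiple of the norm. So it suffices to show that its trace is at most $n$.

Let $p:S=\mathrm{Bl}_b\Pi\to\mathcal P$ be the projection, and let $E$ be the exceptional curve. The group $IH^2(S,V_{\mathbb Q})$ is a pure Hodge structure of weight three. It is primitive, because $IH^0=IH^4=0$, so the intersection form polarizes it [Sai].

For $v\in H^{1,0}(A_b)$, put
$$\|v\|^2=i\int v\wedge\bar v\wedge\frac{\theta^{n-1}}{(n-1)!}.$$
The class $\gamma(v)=[E]\otimes v\in IH^2(S,V_{\mathbb C})$ has type $(2,1)$. Since $E^2=-1$, its Hodge norm is $\|v\|$.

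Choose an orthonormal basis $(\mu_a)$ of $\Lambda_{\mathbb R}$, and extend $\mu\mapsto\operatorname{ev}_b(\mu)^*v$ linearly. Then
$$w=\sum_a\operatorname{ev}_b(\mu_a)^*v\otimes\mu_a$$
is a $\Gamma$-invariant holomorphic 1-form on $C$ with values in $\Lambda_{\mathbb C}$. It defines a class in $H^1(\mathcal P,j_*\Lambda_{\mathbb C})$, with
$$\|w\|^2=\frac1{|\Gamma|}\sum_a\|\operatorname{ev}_b(\mu_a)^*v\|_C^2.$$

Over the set $\mathcal P^\circ$ of transverse lines, the only nonzero direct image of $j_*V_{\mathbb Q}$ under $p$ is $\mathcal H_{\mathbb Q}$. The Leray spectral sequence therefore gives a morphism of mixed Hodge structures
$$H^1_c(\mathcal P^\circ,\Lambda_{\mathbb Q})\to H^2_c(p^{-1}\mathcal P^\circ,j_*V_{\mathbb Q})\to IH^2(S,V_{\mathbb Q}).$$
It preserves cup products up to sign. As the target is pure, it factors through the top weight quotient $H^1(\mathcal P,j_*\Lambda_{\mathbb Q})$. Thus $w$ has an image $\tilde w$ of type $(2,1)$, with $\|\tilde w\|=\|w\|$.

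The pairing with $\gamma(v)$ is computed by restriction to $E$. After base change to $C$, the cohomology class of a section $\mu$ restricts on $E$ to the map induced by $\operatorname{ev}_b(\mu)$ on $H^1$. So the Hermitian product of $\tilde w$ and $\gamma(v)$ has absolute value $\|w\|^2$. The Cauchy–Schwarz inequality gives $\|w\|\le\|v\|$.

Finally, $\theta=i\sum_{m=1}^n v_m\wedge\bar v_m$ for an orthonormal basis $(v_m)$. Summing over this basis gives $\sum_a d(\mu_a)\le n$. ∎

Let $\mu\in\Lambda^w$ have a $\Gamma$-orbit of size $N$. Let $Y_\mu\to\mathbb G_b$ be a smooth projective model of the corresponding cover of degree $N$. Choose an integer $M>0$ with $M\mu\in\Lambda$. Then $\operatorname{ev}_b(M\mu)$ is a morphism $Y_\mu\to A_b$.

**Lemma 5.2.** *There is a morphism $g:Y_\mu\to A_b$ with $Mg=\operatorname{ev}_b(M\mu)$.*

*Proof.* The assertion is that a certain finite étale cover of $Y_\mu$ has a section. By Bertini's theorem, it suffices to check this over a general pencil.

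Fix a general plane $\Pi$, put $\Sigma=\operatorname{Sing}(\Delta\cap\Pi)$, and let $b$ vary in $\Pi\setminus\Delta$. A line of $\Pi$ which is not transverse to $\Delta$ either is tangent to $\Delta$ or meets $\Sigma$. Reflections act trivially on the finite group $F=\Lambda^w/\Lambda$. So $F$ extends to a local system on the set of lines avoiding $\Sigma$.

For a flag $b\in\ell$, let $\mathcal T_{b,\ell}$ be the set of homomorphisms $\Lambda^w\to A_b$ which extend evaluation on $\Lambda$. These sets form a torsor under $F^\vee\otimes V_b$, where $F^\vee=\operatorname{Hom}(F,\mathbb Q/\mathbb Z)$.

This torsor has trivial local monodromy around the tangent lines. Indeed, on the local double cover any such homomorphism $\phi$ extends across the ramification divisor. There $\phi(\alpha)=0$ by Lemma 4.3. Since $(s_\alpha-1)\Lambda^w\subset\mathbb Z\alpha$, we get $\phi\circ s_\alpha=\phi$ on that divisor. The covering involution therefore preserves the branch $\phi$.

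Let $\mathcal P'_b$ be the pencil of lines through $b$ avoiding $\Sigma$. The torsor extends over it and has a class
$$\kappa_b\in K_b\otimes V_b,\qquad K_b=H^1(\mathcal P'_b,F^\vee).$$

Let $D$ be the union of the lines joining two points of $\Sigma$. The finite groups $K_b$ form a local system on $\Pi\setminus(D\cup\Sigma)$, and $\kappa_b$ is invariant under $\pi_1(\Pi\setminus(D\cup\Delta))$.

By Proposition 3.1(c), no component of $\Delta\cap\Pi$ lies in $D$. So the meridians of $\Delta$ act trivially on $K_b$, while they generate the monodromy group of $V$. By Proposition 3.1(e), $V/pV$ has no invariants for any prime $p$. Filtering $K_b$, we conclude that $\kappa_b=0$.

Thus $\mathcal T$ has a section $\phi$ over the pencil, and $\phi(\mu)$ is the required lift. ∎

**Proposition 5.3.** *Let $\mu\in\Lambda^w$ have a $\Gamma$-orbit of size $N$. If $1\le j\le\rho(\mu)$, then*
$$N\Big(\frac{|\mu|^2}{r}\Big)^j\ \ge\ \prod_{i=0}^{j-1}\Big(1-\frac in\Big).\tag{6}$$

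*Proof.* Let $g$ be as in Lemma 5.2, and let $h$ be the pull-back to $Y_\mu$ of the hyperplane class of $\mathbb G_b$. Put $c_j=(g^*\theta)^jh^{n-1-j}$. Then $c_0=N$, $c_1=N\,d(\mu)$, and $c_j>0$ for $j\le\rho(\mu)$.

Both classes are nef, so the sequence $(c_j)$ is log-concave by the Khovanskii–Teissier inequalities. Lemma 5.1 then gives
$$c_j\le N\big(n|\mu|^2/r\big)^j.$$

The class $g_*(h^{n-1-j})$ is integral. It equals $M^{-2j}\operatorname{ev}_b(M\mu)_*(h^{n-1-j})$, so it is invariant under monodromy in $b$. By (2), it is a positive integer multiple of the indivisible class $\theta^{n-j}/(n-j)!$. Hence $c_j\ge n!/(n-j)!$. ∎

## 6. The possible root systems

**Proposition 6.1.** *Either the general $(A_b,\theta)$ is the Jacobian of a smooth curve, or $n=5$ and $\lambda\in\Lambda$.*

*Proof.* An indecomposable principally polarized abelian variety of dimension at most three is a Jacobian. So assume $n\ge4$. Then $r\ge5$ by (3).

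For $j=2,3,4$, the right side of (6) is at least $3/4$, $3/8$ and $24/125$ respectively. For $j=4$ we use that $\rho\ge4$ forces $n\ge5$.

Every weight $\nu$ of $R_0$ can be written
$$\nu=\omega+\alpha_1+\dots+\alpha_p,\qquad 2p\le|\nu|^2-|\omega|^2,\tag{7}$$
where the $\alpha_i$ are roots and $\omega$ is zero or minuscule. To see this, subtract a root $\alpha$ with $\nu\cdot\alpha\ge2$ for as long as one exists.

**Type $A_m$.** The standard weights $e_i$ have norm $m/(m+1)$, and their orbits have size at most $2k(m+1)$. For $j=2$, the left side of (6) is at most $2/(k(m+1))<2/5$. So $\rho(e_i)\le1$.

A minuscule weight is, up to sign, a sum of $a\le(m+1)/2$ standard weights. Its norm is $a(m+1-a)/(m+1)\ge a/2$. A root is a difference of two standard weights. By (7), $\lambda$ is therefore a sum of at most $2|\lambda|^2=n-1$ vectors with $\rho\le1$.

On $\widetilde{\mathbb G}_b$, the map $\ell\mapsto s(b)$ agrees, up to translation, with the sum of the corresponding maps from Lemma 5.2. So $\Theta_b$ is a sum of $n-1$ curves.

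Schreieder's theorem [Sch] says that an indecomposable principally polarized abelian variety is a Jacobian if its theta divisor is the sum of a curve and a subvariety of codimension two. So $A_b$ is a Jacobian.

**Type $D_m$, $m\ge4$.** We show that this does not occur. Let $e_1,\dots,e_m$ be the standard orthonormal weights of a factor.

If $m\ge5$, their orbits have size at most $2r$, and (6) gives $\rho(e_i)\le1$. If $m=4$, their orbits have size at most $24k$, so $\rho(e_i)\ge2$ would give $3/(2k)\ge1-1/n$. As $r\ge5$, this forces $k=2$ and $n=4$. But then $|\lambda|^2=3/2$, whereas weights of $D_4$ have integer norms. So $\rho(e_i)\le1$ in all cases.

By (5) and subadditivity, some nonzero component $\lambda'$ of $\lambda$ satisfies $\rho(\lambda')\ge2|\lambda'|^2$. Now $\rho(\lambda')$ is at most the number of nonzero coordinates of $\lambda'$. So these coordinates lie in $\frac12+\mathbb Z$, and $2|\lambda'|^2\le m$. At most $m/8$ of them have absolute value greater than $\frac12$. After renumbering and changing signs, the first three equal $\frac12$.

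In the notation of Lemma 4.4, write $Q_{e_i}=p_ip_i^{\,t}$. Let $G$ be the symmetric $3\times3$ matrix with entries $G_{ij}=p_i^{\,t}Q_\lambda^{-1}p_j$. For $x=x_1e_1+x_2e_2+x_3e_3$,
$$\det Q_{\lambda+x}=\det Q_\lambda\cdot\det\big(1+\operatorname{diag}(x_1,x_2,x_3)\,G\big).$$

The vectors $-2e_i$, $e_i-e_j$ and $-2e_1-e_2-e_3$ lie in the root lattice. Adding any of them to $\lambda$ increases the norm by $2$. By Lemma 4.4(b), they give in turn
$$G_{ii}=\tfrac12,\qquad G_{ij}^2=-\tfrac34\ \ (i\ne j),\qquad 4G_{12}G_{13}G_{23}=-G_{12}^2-G_{13}^2=\tfrac32.$$
Squaring the last equation gives $-27/4=9/4$, a contradiction.

**Type $E$, $k\ge2$.** The left side of (6) is bounded as follows.

| $\mu$ | norm | $N$ at most | $j$ | left side at most |
|---|---|---|---|---|
| root of $E_6$ | $2$ | $72k$ | $4$ | $8/(9k^3)$ |
| root of $E_7$ | $2$ | $126k$ | $4$ | $288/(343k^3)$ |
| root of $E_8$ | $2$ | $240k$ | $4$ | $15/(16k^3)$ |
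| minuscule for $E_6$ | $4/3$ | $54k$ | $3$ | $16/(27k^2)$ |
| minuscule for $E_7$ | $3/2$ | $56k$ | $3$ | $27/(49k^2)$ |

The first three bounds are less than $1/8<24/125$. The last two are less than $1/4<3/8$. So $\rho\le3$ on roots and $\rho\le2$ on minuscule weights. By (7), $\rho(\lambda)\le\frac32|\lambda|^2$, which contradicts (5).

**Type $E$, $k=1$.** By (3), either $n\le5$, or $n=6$ and $R=E_8$. The second case is impossible, because $|\lambda|^2=5/2$ is not a norm in $E_8$.

The $\Gamma$-conjugates of $\lambda$ give distinct points in a general fibre of the Gauss map of $\Theta_b$. So there are at most $\theta^n=n!$ of them. Nonzero Weyl orbits in type $E$ have at least $27$ elements, which excludes $n=4$.

Thus $n=5$ and $|\lambda|^2=2$. In type $E$, a weight of norm $2$ is a root, so $\lambda\in\Lambda$. (The bound $5!=120$ also forces $R=E_6$.) ∎

## 7. Recovering the K3 surface and the cubic fourfold

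We use Huybrechts's theorem that birational hyperkähler manifolds are deformation equivalent [Hu].

### 7.1. The Jacobian case

Suppose that the general fibre is a Jacobian.

*The family of curves.* By Serre's form of the Torelli theorem [Se], there is a curve $\mathcal C$ over $\mathbb C(B)$ such that $A$ is the twist of $\operatorname{Jac}\mathcal C$ by a quadratic character $\varepsilon$. In the hyperelliptic case we may take $\varepsilon=1$.

A principally polarized abelian variety has a unique torsor equipped with a theta divisor. So the generic fibre of $X$ is $\operatorname{Pic}^{n-1}\mathcal C$, twisted by $\varepsilon$ through $D\mapsto K-D$.

Suppose that $\mathcal C$ is not hyperelliptic, so $n\ge3$. The Gauss fibre over $T_b\ell$ consists of the $(n-1)$-element subsets of a canonical divisor with $2n-2$ distinct points. Each point of this fibre lies on a ruling, so it is rational over $\mathbb C(\ell)$.

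A Galois element over $\mathbb C(\ell)$ with $\varepsilon=-1$ would thus give a permutation sending every such subset to its complement. This is impossible for $n\ge3$. Hence $\varepsilon$ is trivial on a general line, and it is trivial by Bertini's theorem. So in all cases $X$ is birational to $\operatorname{Pic}^{n-1}\mathcal C$.

*The surface over a line.* Let $\pi:Y_\ell\to\ell$ be the relatively minimal model of $\mathcal C$ over a general line, with fibre class $F$. It is semistable because its Jacobian is, and $\pi_*\omega_{Y_\ell/\ell}=T_B|_\ell$. So $p_g=1$ and $h^1(\mathcal O)=0$. There are at least $6n+18$ nodes in the fibres, so Noether's formula gives
$$K_{Y_\ell}^2\le24-\big(4-4n+6n+18\big)=2-2n.$$

The minimal model $S$ is therefore obtained by at least $2n-2$ blow-downs. Let $E_i$ be the total exceptional divisors and $H$ the image of $F$. Relative minimality gives $E_i\cdot F\ge1$, while
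$$2n-2=K_{Y_\ell}\cdot F=K_S\cdot H+\sum_iE_i\cdot F.$$
So there are exactly $2n-2$ blow-downs, each $E_i\cdot F=1$, $K_S^2=K_S\cdot H=0$, and $H^2=2n-2$. By the Hodge index theorem $K_S\equiv0$, so $S$ is a K3 surface. The pull-back of $H$ is $K_{Y_\ell}+F$.

*The linear system.* Spread $\mathcal C$ out over an open subset of $B$. Let $\psi:\mathcal C\to I\to B^\vee$ be induced by the canonical map. Since
$$H^0(K_{Y_\ell}+F)=H^0(T_B(-1)|_\ell)=H^0(T_B(-1)),$$
the restriction of $\psi$ to $Y_\ell$ is given by $|H|$. It contracts the sections contained in the $E_i$. These sections meet $\mathcal C_b$ in the zeros of the canonical form spanning $T_b\ell$.

Let $y\in\mathcal C_b$ be general. We have shown that over a general line through $b$ in the hyperplane $\psi(y)\subset B$, there is a section through $y$ on which $\psi$ is constant.

Consider the component through $y$ of the fibre of $\psi$. It dominates the hyperplane $\psi(y)$, and it is generically finite over it. The degree is one, because the preimage of a general line is irreducible and contains a section.

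Consequently, $Y_\ell$ maps birationally to the base of the Stein factorization of $\psi$. That base is thus birational to $S$, and $\mathcal C$ is birational to the universal curve of $|H|$. This is case 1 of Theorem A.

*The deformation type.* Tensoring with $H$ shows that $X$ is birational to the moduli space of sheaves on $S$ with Mukai vector $(0,H,2n-2)$, for a generic polarization. Write $H=eH_0$ with $H_0$ primitive.

- If $e=1$, this space is of $\mathrm{K3}^{[n]}$ type [Y].
- If $e=2$ and $H_0^2=2$, it has a resolution of OG10 type [PR].
- Otherwise it is singular, locally factorial and terminal [KLS].

The last case is impossible. By a result of Namikawa, every $\mathbb Q$-factorial terminal minimal model of a projective hyperkähler manifold is smooth (see [GLR, §6]).

### 7.2. The remaining case

Suppose that the general fibre is not a Jacobian. By Proposition 6.1, $n=5$ and $\lambda\in\Lambda$.

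*The cubic.* The section $o=s-\lambda$ is the unique section over $\ell$ with $\lambda_o=0$. Its value at $b$ is a rational map $\mathbb G_b\dashrightarrow X_b$, hence constant. So $o$ is the restriction of a rational section of $f$, defined outside codimension two. Its conormal bundle is $T_B$, and $o^*\theta=\mathcal O(-3)$ by Lemma 4.1.

Let $m$ be the multiplicity of $\Theta$ along $o$. The leading term of the equation of $\Theta$ is a nonzero element of
$$H^0\big(B,(\operatorname{Sym}^mT_B)(-3)\big)=H^0\big(I,\mathcal O(m-3,m)\big).$$
Hence $m\ge3$.

We use two results of Casalaina-Martin [CM] on indecomposable principally polarized abelian varieties of dimension $g\le5$:

- the theta divisor has multiplicity at most $(g+1)/2$ at every point;
- if $g=5$ and there is a triple point, the variety is a hyperelliptic Jacobian or the intermediate Jacobian of a smooth cubic threefold.

In the hyperelliptic case, the projectivized tangent cone at the triple point is the secant variety of a rational normal quartic, by the Riemann–Kempf theorem. In the other case it is the cubic threefold itself [Be].

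So $m=3$, and the leading term is a cubic form on $B^\vee=\mathbb P^5$. It defines a cubic fourfold $W$ whose general hyperplane section $W_b$ is smooth, with intermediate Jacobian $A_b$. In particular, $W$ has at most isolated singularities.

*Smoothness.* Suppose that $x\in W$ is singular, and let $b$ be a general hyperplane through $x$. By Proposition 3.1(c), $b\notin\Delta$. So $\Theta_b$ is a theta divisor with a triple point, whose projectivized tangent cone $W_b$ has exactly one singular point.

But by the results just quoted, this cone is smooth or singular along a curve if $A_b$ is indecomposable, and it is reducible if $A_b$ is decomposable. This contradiction shows that $W$ is smooth.

*Conclusion.* For general $b$, exactly two polarized isomorphisms $A_b\cong J(W_b)$ respect the identification of tangent cones, and they differ by sign. So $A$ is a quadratic twist of the family of intermediate Jacobians. Both families have unipotent monodromy in codimension one. The twist is therefore unramified on $\mathbb P^5$, hence trivial.

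Using the section $o$, we see that $X$ is birational to the intermediate Jacobian fibration of $W$. For every smooth cubic fourfold, this fibration has a hyperkähler compactification of OG10 type [LSV, Sac]. This completes the proof of Theorem A. ∎

### 7.3. Proof of Corollary B

The sublattice $\mathbb Zl\oplus\mathbb Zm$ is saturated [DHMV, §2.2]. As in the proof of [DHMV, Theorem 3.1], we may deform $X$ so that this sublattice is $\operatorname{Pic}X$ and, after changing both signs if necessary, $l$ is nef. Then $X$ is projective.

By the SYZ theorem [EM, OAI], a multiple of $l$ defines a Lagrangian fibration $f$. Its base is $\mathbb P^n$ [OAI]. It has no multiple fibres in codimension one, and $f^*\mathcal O(1)$ is primitive [KOS, KV]. So $f^*\mathcal O(1)=l$, and Theorem A applies.

The $\mathrm{K3}^{[n]}$ and OG10 types both carry such classes $l,m$ [DHMV, §3.3]. They are distinguished by $b_2=23$ and $b_2=24$. This gives the remaining assertions. ∎
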